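\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Slow Convergence of Special Lagrangians]{Slow Convergence of Special Lagrangian Submanifolds to their Tangent Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\in\N$ we construct a special Lagrangian submanifold with an isolated singularity that approaches its regular, multiplicity one tangent cone exactly at the rate $|\log r|^{-1/n}$. Thus the logarithmic rate in Simon's uniqueness theorem has no universal exponent, even for calibrated submanifolds. The cases $n=2$ and $n=1$ occur for the Harvey--Lawson cones in $\CC^8$ and $\CC^9$. These two cones are not Jacobi integrable, which answers a question of Joyce. The proof rests on an iterated expansion along non-trivial zero modes, a method from the theory of degenerate stability. The main step is to find cones for which a prescribed number of terms in this expansion cancel.
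\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Special Lagrangian cones}
An oriented $m$-dimensional submanifold of $\CC^m$ is \textit{special Lagrangian} if it is Lagrangian and $dz_1\wedge\dots\wedge dz_m$ restricts to a constant multiple of its volume form. Harvey and Lawson \cite{HaLa} showed that such submanifolds are calibrated and therefore minimize area. We call a special Lagrangian cone \textit{regular} if its link $\Sigma\subset\mathbb S^{2m-1}$ is a compact, connected, embedded submanifold. The basic example is the Harvey--Lawson cone
\[
C^m_{HL}\coloneqq\{z\in\CC^m:\ |z_1|=\dots=|z_m|,\ z_1\cdots z_m\in[0,\infty)\}\,,\qquad m\geq3\,,
\]
whose link is a flat torus.

The infinitesimal deformations of a regular special Lagrangian cone correspond to the solutions of $(\Delta_\Sigma+2m)v=0$, which we call \textit{zero modes}. Those induced by $SU(m)$ are \textit{trivial}. The cone is \textit{Jacobi integrable} if every zero mode is the velocity of a smooth family of minimal Legendrian submanifolds through $\Sigma$; see \cite[Section 6]{Jo1}. Joyce \cite[Section 3.2]{Jo2} found that $C^m_{HL}$ has non-trivial zero modes precisely for $m=8$ and $m=9$. He asked whether these two cones are Jacobi integrable and expected that they are not. The same two dimensions are exceptional in the work of Collins and Li \cite{CoLi} on cylindrical tangent cones.

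\subsection{Convergence to the tangent cone -- our main results}
Let $X$ be a minimal submanifold with an isolated singularity at the origin. Suppose that it has a multiplicity one tangent cone with smooth link $\Sigma$, and consider the Hausdorff distance
\[
\delta_X(r)\coloneqq\dist_H\big(r^{-1}(X\cap\partial B_r),\Sigma\big)\,.
\]
Allard and Almgren \cite{AlAl} proved that $\delta_X(r)$ decays like a power of $r$ if all Jacobi fields of $\Sigma$ are integrable. Joyce \cite[Theorem 6.8]{Jo1} gave the special Lagrangian version of this result, and power decay is part of the definition of a conical singularity in his theory. Without integrability, Simon \cite{Si} proved that the tangent cone is still unique. His method yields
\begin{equation}\label{simon}
\delta_X(r)=\mathcal O(|\log r|^{-\gamma})
\end{equation}
with some $\gamma>0$ that depends on the cone through a \L ojasiewicz exponent; see also \cite{EnSpVe}.

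Adams and Simon \cite{AdSi} showed that logarithmic decay does occur for minimal submanifolds. They construct slowly converging solutions whenever the first obstruction to integrability satisfies a sign condition, and the order of this obstruction determines the exponent. Related examples for harmonic maps and the Yamabe flow are in \cite{GuWh,CaChRu}, and general restrictions on the asymptotics are in \cite{ChHu}. These results do not say which orders of obstruction are realized by cones in Euclidean space. To our knowledge, it was not known whether arbitrarily small exponents are needed in \eqref{simon}, nor whether a special Lagrangian submanifold can converge logarithmically at all. We settle both questions.

\begin{theorem}[Arbitrarily slow logarithmic convergence]\label{thm1}
For every $n\in\N$ there are a dimension $m$, a regular special Lagrangian cone $C\subset\CC^m$, and a smooth, properly embedded special Lagrangian submanifold $X$ of $B_1\setminus\{0\}\subset\CC^m$ whose tangent cone at the origin is $C$, with multiplicity one, and for which
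\begin{equation}\label{rate}
\delta_X(r)\asymp|\log r|^{-1/n}\qquad\text{as }r\to0\,.
\end{equation}
Likewise, for every $n\in\N$ there is a special Lagrangian submanifold of the complement of a ball that converges to a regular cone at this rate as $r\to\infty$.
\end{theorem}

The closure of $X$ is a calibrated current without boundary in $B_1$. Hence no $\gamma>0$ in \eqref{simon} works for all area minimizers. Moreover, the origin is not a conical singularity of $X$ in the sense of \cite{Jo1}, so the integrability assumption in Joyce's theorem cannot be dropped. The first two rates occur already for the classical cones.

\begin{theorem}[The exceptional Harvey--Lawson cones]\label{thm2}
The cones $C^8_{HL}$ and $C^9_{HL}$ are not Jacobi integrable. The first assertion of Theorem \ref{thm1} holds with $C=C^8_{HL}$ for $n=2$ and with $C=C^9_{HL}$ for $n=1$.
\end{theorem}

For general $n$ our construction gives a very large dimension $m$, and we do not know whether the exponents stay bounded away from zero in a fixed dimension. Nor do we decide whether $C^8_{HL}$ and $C^9_{HL}$ are isolated among special Lagrangian cones up to unitary motions.

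\subsection{A reformulation}\label{sec:ref}
We work near twisted products of spheres, a class of cones that contains $C^m_{HL}$. For the twisted product construction see \cite{CaLiUr,HaKa}.

Let $p_1,\dots,p_k$ be positive integers, each even or equal to $1$, and at least one equal to $1$. Put $m\coloneqq\sum_jp_j$. Let $S_j$ be the unit sphere of $\R^{p_j}$ if $p_j$ is even, and $S_j\coloneqq\{1\}$ otherwise. With $\T\coloneqq\R/2\pi\Z$, the group
\[
T\coloneqq\Big\{\theta\in\T^k:\ \sum_jp_j\theta_j=0\Big\}
\]
is a connected torus. We write $\partial_j$ for the derivative along its tangent vector $e_j-\frac{p_j}m(1,\dots,1)$, so that $\sum_j\partial_j=0$. To a function $f(t,\theta)$ that is small in $C^2$ we associate the map
\begin{equation}\label{param}
\begin{split}
(t,\theta,\omega)&\mapsto z=(w_1\omega_1,\dots,w_k\omega_k)\in\CC^m\,,\qquad\theta\in T\,,\ \omega_j\in S_j\,,\\
w_j&\coloneqq e^{t/2}\sqrt{\frac{p_j+\partial_jf}m}\,\exp\Big(i\theta_j-\frac im(f+\partial_tf)\Big)\,.
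\end{split}
\end{equation}
Note that $|z|^2=e^t$. For $f=0$ the image is a cone $C$. Its link $\Sigma$ is an embedded copy of the quotient of $T\times\prod_jS_j$ by the \textit{flips} $(\theta_j,\omega_j)\mapsto(\theta_j+\pi,-\omega_j)$, where $p_j$ is even. If all $p_j$ equal $1$, then $C=C^m_{HL}$.

The Liouville form $\operatorname{Im}(\bar z\cdot dz)$ pulls back to $\sum_j|w_j|^2\,d\arg w_j=-\frac1m\,d(e^t\partial_tf)$, so \eqref{param} is Lagrangian. The form $dz_1\wedge\dots\wedge dz_m$ pulls back, up to sign, to the product of
\[
w_1^{p_1}\cdots w_k^{p_k}\,d\log w_1\wedge\dots\wedge d\log w_k
\]
with the volume forms of the $S_j$. We evaluate it on the constant complex frame $Z_l\coloneqq\partial_l+\frac{2ip_l}m\partial_t$, $l=1,\dots,k$, of $\R\times T$, which satisfies $Z_l(t/2+i\theta_j)=i\delta_{jl}$. It follows that the phase of \eqref{param} differs from the constant phase of $C$ by $-\F(f)$, where
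\begin{equation}\label{F}
\F(f)\coloneqq f+\partial_tf-\arg\det\Big(\delta_{jl}-\frac i2\,\frac{Z_l\partial_jf}{p_j+\partial_jf}-\frac1mZ_l(f+\partial_tf)\Big)_{j,l}\,.
\end{equation}
Thus $C$ is a regular special Lagrangian cone, and small solutions of $\F(f)=0$ give special Lagrangian immersions. The linearization of $\F$ at $0$ is
\begin{equation}\label{lin}
\mathcal L\coloneqq B\partial_t^2+A\partial_t+L\,,\qquad A\coloneqq\frac{m+2}m\,,\quad B\coloneqq\frac2m\,,\quad L\coloneqq1+\frac12\sum_j\frac{\partial_j^2}{p_j}\,.
\end{equation}
On functions of $\theta$ we have $2mL=\Delta_\Sigma+2m$.

We shall use functions of fewer variables. Choose $b_1,\dots,b_k\in\Z^D$ with $b_j\in2\Z^D$ whenever $p_j$ is even, and assume that the vectors $a_j\coloneqq b_j-\frac{p_j}m\sum_lb_l$ span $\R^D$. Let $\Gamma\subset GL_D(\Z)$ be a finite group that permutes the pairs $(p_j,a_j)$, counted with multiplicity. We call these data a \textit{configuration}. The map
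\[
T\ni\theta\mapsto s\coloneqq\sum_j\theta_jb_j\in\T^D
\]
is onto and invariant under the flips, and $\partial_j=a_j\cdot\nabla$ on functions of $s$. A function of $s$, or of $(t,s)$, is called \textit{symmetric} if it is $\Gamma$-invariant and odd in $s$. The operator $\F$ preserves symmetry. Indeed, $\Gamma$ conjugates the matrix in \eqref{F} by permutation matrices, and passing from $f(t,s)$ to $-f(t,-s)$ replaces it by its complex conjugate at $-s$.

Let $\F_0$ be the restriction of $\F$ to $t$-independent functions. For these the matrix in \eqref{F} fixes $(1,\dots,1)$, and its last summand takes values in the span of this vector and annihilates it. That summand therefore does not affect the determinant. By cyclicity of the trace,
\begin{equation}\label{F0}
\F_0(f)=f+\tr\arctan\Big(\frac12G(\nabla f)\nabla^2f\Big)\,,\qquad G(\xi)=\sum_j\frac{a_j\otimes a_j}{p_j+a_j\cdot\xi}=\sum_{q\geq2}\frac{(-1)^q\,\nabla^2M_q(\xi)}{q(q-1)}\,,
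\end{equation}
where
\[
M_q(\xi)\coloneqq\sum_jp_j^{1-q}(a_j\cdot\xi)^q
\]
are the \textit{moments} of the configuration. We use the same letter for a form and its polarization, and we write $\langle\,\cdot\,\rangle$ for the mean over the torus. Then $\F_0(f)=Lf+\mathcal Q(f,f)+\mathcal C(f)+\dots$ with
\begin{equation}\label{LQC}
\begin{gathered}
Le^{i\alpha\cdot s}=\big(1-\tfrac12M_2(\alpha)\big)e^{i\alpha\cdot s}\,,\qquad\langle f\,\mathcal Q(g,h)\rangle=\tfrac14\langle M_3(\nabla f,\nabla g,\nabla h)\rangle\,,\\
\mathcal C(f)=\tfrac1{24}\Div\big((\nabla M_4)(\nabla f)\big)-\tfrac1{24}\tr\big((G(0)\nabla^2f)^3\big)\,.
\end{gathered}
\end{equation}

\subsection{Strategy of the proof}
Our starting point is the iterated Bianchi--Egnell strategy of Frank \cite{Fr}, in the form developed by Frank and Peteranderl \cite{FrPe} for the Caffarelli--Kohn--Nirenberg inequality. One moves along a non-trivial zero mode, corrects the transversal directions by solving an inhomogeneous linear equation, and computes what remains.

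Suppose that the symmetric functions in the kernel of $L$ are the multiples of one function $v\neq0$. Solving order by order, we find unique numbers $\kappa_q$ and symmetric trigonometric polynomials $u_q\perp v$ such that, as formal power series in $x$,
\begin{equation}\label{formal}
\F_0\Big(xv+\sum_{q\geq2}x^qu_q\Big)=\Big(\sum_{q\geq2}\kappa_qx^q\Big)v\,.
\end{equation}

\begin{definition}
A configuration has \textit{order} $n\in\N$ if the symmetric kernel of $L$ is one-dimensional and $\kappa_{n+1}$ is the first non-zero coefficient in \eqref{formal}.
\end{definition}

If $\kappa_2=0$, then $u_2=-L^{-1}\mathcal Q(v,v)$, and the symmetry of $\mathcal Q$ in \eqref{LQC} gives
\begin{equation}\label{k3}
\kappa_3\langle v^2\rangle=\langle v\,\mathcal C(v)\rangle-2\big\langle\mathcal Q(v,v)\,L^{-1}\mathcal Q(v,v)\big\rangle\,.
\end{equation}
This is the counterpart of the quartic coefficient in the secondary non-degeneracy condition of \cite{FrPe}. There the task is to show that the contribution of the correction does not cancel the direct term. That paper also describes the higher conditions to which a cancellation would lead. Here we bring about such a cancellation, and then repeat it as often as we wish.

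The first proposition turns the order into a rate. It follows the idea of Adams and Simon \cite{AdSi}. We include a proof, since \eqref{F} is not written in the variational form they use.

\begin{proposition}[Slow solutions along a zero mode]\label{prop1}
Consider a configuration of order $n$. Let $J=(-\infty,-t_0]$ or $J=[t_0,\infty)$, and assume that
\begin{equation}\label{x}
x(t)^{-n}=n\kappa_{n+1}t/A
\end{equation}
has a continuous real solution on $J$. If $t_0$ is large enough, then $\F(f)=0$ has a solution on $J\times\T^D$, smooth in the interior, such that $f-x(t)v$ and its derivatives up to order two are $\mathcal O(|x(t)|^{3/2})$.
\end{proposition}

For odd $n$ both half-lines are allowed. For even $n$ we need $\kappa_{n+1}<0$ at the origin and $\kappa_{n+1}>0$ at infinity.

\begin{proposition}[Obstructions for the Harvey--Lawson cones]\label{prop2}
The cone $C^8_{HL}$ carries a configuration of order $2$ with $\kappa_3<0$, and $C^9_{HL}$ carries a configuration of order $1$. Neither cone is Jacobi integrable.
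\end{proposition}

\begin{proposition}[Degeneracy of prescribed order]\label{prop3}
For every $n\in\N$ there is a configuration of order $n$. If $n$ is even, the sign of $\kappa_{n+1}$ can be prescribed.
\end{proposition}

The difficulty in Proposition \ref{prop3} is that configurations form a countable set, while we have to solve several equations exactly. We first treat the moments as real parameters and give $L$ many small eigenvalues. After rescaling, \eqref{formal} becomes a finite-dimensional system that a geometric sequence solves to high order. We then move to rational moments and show that these come from a configuration.

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Take a configuration from Proposition \ref{prop2} or \ref{prop3}, with the appropriate sign, and the function $f$ from Proposition \ref{prop1}. Let $X$ be the image of \eqref{param}. As $f$ is invariant under the flips, the slice $r^{-1}(X\cap\partial B_r)$, $r^2=e^t$, is the image of a map on $\Sigma$ that is $\mathcal O(|x(t)|)$-close in $C^1$ to the inclusion. After shortening $J$, the special Lagrangian $X$ is therefore properly embedded. Its rescalings converge to $C$ as one-sheeted graphs, and $\delta_X(r)\lesssim|x(t)|$.

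The squared norm of the $j$-th block of $z$ equals $p_j/m$ on $\Sigma$ and $(p_j+a_j\cdot\nabla f)/m$ on the slice. Since $a_j\cdot\nabla v\not\equiv0$ for some $j$, we also have $\delta_X(r)\gtrsim|x(t)|$. By \eqref{x}, $|x(t)|\asymp|\log r|^{-1/n}$. A dilation makes the ball a unit ball. Finally, the statement on integrability is contained in Proposition \ref{prop2}.
\end{proof}

The three propositions are proved in Sections \ref{sec2}, \ref{sec3}, and \ref{sec4}. The arithmetic lemma needed for the last one is postponed to Section \ref{sec5}.

\section{Slow solutions along a zero mode}\label{sec2}

\subsection{Proof of Proposition \ref{prop1}}
We abbreviate $\kappa\coloneqq\kappa_{n+1}$ and denote $t$-derivatives by dots. By \eqref{x},
\begin{equation}\label{xode}
A\dot x=-\kappa x^{n+1}\,,\qquad(n+1)\kappa x^n=\frac{A\beta}t\,,\qquad\beta\coloneqq1+\frac1n\,.
\end{equation}
All implicit constants below are independent of $t_0$, provided $t_0$ is large.

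\emph{Step 1.} Let $U(y)\coloneqq yv+\sum_{q=2}^{n+1}y^qu_q$. We look for a solution of the form
\[
f=U(y(t))+R\,,\qquad y=x+\chi\,,
\]
with a scalar function $\chi(t)$ and a symmetric function $R$ that is orthogonal to $v$ for each $t$. Let $\zeta$ be the vector consisting of $\dot y$, $\ddot y$, $R$, and the derivatives of $R$ up to order two. Then $\F(f)$ is a smooth function of $(s,y,\zeta)$ near $y=0$, $\zeta=0$. Its value at $\zeta=0$ is given by \eqref{formal}, and its $\zeta$-derivative at $(y,\zeta)=0$ by \eqref{lin}. Taylor's formula yields
\[
\F(f)=\big(B\ddot y+A\dot y+\kappa y^{n+1}\big)v+\mathcal LR+\mathcal N\,,
\]
where $\mathcal N$ is a sum of terms $y^{n+2}$, $y\zeta_i$, and $\zeta_i\zeta_j$, each multiplied by a smooth function of $(s,y,\zeta)$. Setting $\psi\coloneqq\dot\chi+\beta\chi/t$ and using \eqref{xode}, we rewrite $\F(f)=0$ as
\begin{equation}\label{fixed}
(B\dot\psi+A\psi)v+\mathcal LR=\mathcal G(\chi,R)\,,
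\end{equation}
with the symmetric function
\[
\mathcal G(\chi,R)\coloneqq-\mathcal N-\Big(B\ddot x-B\beta\,\partial_t(\chi/t)+\kappa\big((x+\chi)^{n+1}-x^{n+1}-(n+1)x^n\chi\big)\Big)v\,.
\]

\emph{Step 2.} We invert the left side of \eqref{fixed}. Put
\[
[g]_{j,\mu}\coloneqq\sup_I|x(t_I)|^{-\mu}\|g\|_{H^j(I\times\T^D)}\,,
\]
where $I$ runs through the unit intervals in $J$ and $t_I$ is the midpoint of $I$. Fix an integer $\ell>(D+3)/2$, let $\lambda\coloneqq n+\frac32$, and set
\[
\|(\chi,R)\|\coloneqq[\chi]_{\ell,3/2}+[\dot\chi]_{\ell+1,\lambda}+[R]_{\ell+2,\lambda}\,.
\]
We claim that for symmetric $g$ the equation $(B\dot\psi+A\psi)v+\mathcal LR=g$ has a solution, depending linearly on $g$, with $\|(\chi,R)\|\lesssim[g]_{\ell,\lambda}$.

Write $g=g_1(t)v+g_2$ with $g_2\perp v$. By symmetry, $g_2$ contains only frequencies $\alpha$ with $M_2(\alpha)\neq2$. For these the symbol
\[
-B\sigma^2+iA\sigma+1-\tfrac12M_2(\alpha)
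\]
of $\mathcal L$ has no real zero $\sigma$. Hence its modulus is comparable to $1+|\sigma|^2+|\alpha|^2$ in a strip $|\operatorname{Im}\sigma|\leq c$. On the whole cylinder, the corresponding inverse of $\mathcal L$ therefore maps $H^\ell$ to $H^{\ell+2}$, also with the weights $e^{\pm ct}$. We extend $g_2$ one unit beyond $J$ by a bounded extension operator in $t$, split it into pieces supported in intervals of length two, and apply the inverse to each piece. The results decay exponentially away from these intervals, while the weight $|x|^{-\lambda}$ is a power of $|t|$. Summing, we obtain $R$ with $\mathcal LR=g_2$ and $[R]_{\ell+2,\lambda}\lesssim[g]_{\ell,\lambda}$.

The same argument for the symbol $iB\sigma+A$ gives $\psi$ with $B\dot\psi+A\psi=g_1$ and $[\psi]_{\ell+1,\lambda}\lesssim[g]_{\ell,\lambda}$. Integrating from the endpoint of $J$, we put
\[
\chi(t)\coloneqq|t|^{-\beta}\int_{\pm t_0}^t|\tau|^\beta\psi(\tau)\,d\tau\,.
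\]
The integrand is bounded by a constant times $|\tau|^{-1/(2n)}[g]_{\ell,\lambda}$, so $|\chi|\lesssim|x|^{3/2}[g]_{\ell,\lambda}$. The bounds on the derivatives follow from $\dot\chi=\psi-\beta\chi/t$. This proves the claim.

\emph{Step 3.} If $\|(\chi,R)\|\leq1$, then $[y]_{\ell,1}+[\zeta]_{\ell,n+1}\lesssim1$. Moreover, $[\ddot x]_{\ell,2n+1}+[\partial_t(\chi/t)]_{\ell,2n+1}\lesssim1$. The last term of $\mathcal G$ is a sum of multiples of $x^{n+1-j}\chi^j$ with $j\geq2$. Since $H^\ell(I\times\T^D)$ is an algebra on which smooth functions act in a locally Lipschitz way, we obtain on the unit ball
\[
[\mathcal G(\chi,R)]_{\ell,n+2}\lesssim1\,,\qquad[\mathcal G(\chi,R)-\mathcal G(\chi',R')]_{\ell,n+2}\lesssim\|(\chi-\chi',R-R')\|\,.
\]
Now $[\,\cdot\,]_{\ell,\lambda}\lesssim t_0^{-1/(2n)}[\,\cdot\,]_{\ell,n+2}$. For large $t_0$, Step 2 and the contraction principle thus give a solution of \eqref{fixed} in the unit ball. By Sobolev embedding, $f$ is of class $C^3$ and has the stated asymptotics. As $M_2$ is positive definite, $\F$ is elliptic near $0$, so $f$ is smooth in the interior. \qed

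\section{Obstructions for the Harvey--Lawson cones}\label{sec3}

\subsection{Proof of Proposition \ref{prop2}}
In this section all $p_j$ equal $1$.

\emph{Step 1.} For $m=8$ let $b_1,\dots,b_8$ be the points of $\{0,1\}^3$, and let $\Gamma$ permute the three coordinates. The $a_j$ are the points $(\pm\frac12,\pm\frac12,\pm\frac12)$, so
\[
M_2(\xi)=2|\xi|^2\,,\qquad M_3=0\,,\qquad M_4(\xi)=\frac12\sum_i\xi_i^4+3\sum_{i<l}\xi_i^2\xi_l^2\,.
\]
The integer solutions of $M_2(\alpha)=2$ are $\pm e_i$, and the symmetric kernel is spanned by
\[
v=\sin s_1+\sin s_2+\sin s_3\,,\qquad\langle v^2\rangle=\tfrac32\,.
\]
We have $\mathcal Q(v,v)=0$, hence $\kappa_2=0$. Further, $G(0)$ is twice the identity, and $\langle M_4(\nabla v)\rangle=\frac12\cdot\frac98+3\cdot\frac34=\frac{45}{16}$. By \eqref{k3} and \eqref{LQC},
\[
\frac32\kappa_3=-\frac16\langle M_4(\nabla v)\rangle+\frac13\Big\langle v\sum_i\sin^3s_i\Big\rangle=-\frac{15}{32}+\frac38\,,\qquad\text{so}\qquad\kappa_3=-\frac1{16}\,.
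\]

\emph{Step 2.} For $m=9$ let each of $(1,0)$, $(0,1)$, and $(0,0)$ occur three times among the $b_j$. Put $s_3\coloneqq-s_1-s_2$, and let $\Gamma$ permute $s_1,s_2,s_3$ cyclically. This group permutes the three values $(\frac23,-\frac13)$, $(-\frac13,\frac23)$, $(-\frac13,-\frac13)$ of the $a_j$. Since $M_2(\xi)=2(\xi_1^2-\xi_1\xi_2+\xi_2^2)$, the symmetric kernel is again spanned by $v=\sin s_1+\sin s_2+\sin s_3$, with $\langle v^2\rangle=\frac32$.

With $c_i\coloneqq\cos s_i$, each $a_j\cdot\nabla v$ equals $\frac13(2c_1-c_2-c_3)$ up to a permutation of the indices. The only cubic monomial in the $c_i$ with non-zero mean is $c_1c_2c_3$, and its mean is $\frac14$. Therefore
\[
\frac32\kappa_2=\frac14\langle M_3(\nabla v)\rangle=\frac14\cdot9\cdot\frac{12}{27}\cdot\frac14\,,\qquad\text{so}\qquad\kappa_2=\frac16\,.
\]

\emph{Step 3.} We show that $v$ cannot be integrated, even by non-symmetric deformations. Near $\Sigma$ write the points of the sphere as $z_j=\sqrt{I_j}\,e^{i(\theta_j+\varphi)}$ with $\theta\in T$ and small $\varphi$. The contact form is $d\varphi+\sum_jI_j\,d\theta_j$. Hence every Legendrian submanifold $C^1$-close to $\Sigma$ is given by \eqref{param} with the function $f=-m\varphi$ on $T$. It is minimal if and only if its phase is constant \cite{HaLa}, that is, if and only if $\F_0(f)$ is constant.

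If $v$ were integrable, there would be such a family $f_x=xv+x^2f_2+x^3f_3+\mathcal O(x^4)$. The constant $\F_0(f_x)$ is $\mathcal O(x^2)$. Subtracting it from $f_x$, we may assume $\F_0(f_x)=0$. Then
\[
Lf_2+\mathcal Q(v,v)=0\,,\qquad Lf_3+2\mathcal Q(v,f_2)+\mathcal C(v)=0\,.
\]
For $m=9$ we multiply the first equation by $v$ and obtain $\kappa_2=0$, contrary to Step 2. For $m=8$ we multiply the second equation by $v$. The expression $\langle f\,\mathcal Q(g,h)\rangle=\frac14\sum_j\langle\partial_jf\,\partial_jg\,\partial_jh\rangle$ is symmetric for arbitrary functions on $T$, so $\langle v\,\mathcal Q(v,f_2)\rangle=\langle f_2\,\mathcal Q(v,v)\rangle=0$. We obtain $\kappa_3=0$, contrary to Step 1. \qed

\section{Degeneracy of prescribed order}\label{sec4}

Given $n\in\N$, put
\[
N\coloneqq\lfloor n/2\rfloor+1\,,\qquad d\coloneqq2N+1\,,\qquad D\coloneqq d-1\,.
\]
Thus $n+1=2N-1$ for even $n$, and $n+1=2N$ for odd $n$. We identify $\T^D$ with the quotient of $\T^d$ by the diagonal. The coordinates $s_i$ are indexed modulo $d$, and $\Gamma$ is the group of cyclic shifts. Gradients lie in $\{\xi\in\R^d:\sum_i\xi_i=0\}$, and the frequencies are the integer points of this space.

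The non-zero frequencies are the \textit{roots} $e_i-e_l$, $i\neq l$, and vectors with $|\alpha|^2\geq4$. For $1\leq h\leq N$ we say that the roots $\pm(e_{i+h}-e_i)$ have \textit{height} $h$, and we call those with the plus sign \textit{positive}. The space $K$ of symmetric functions all of whose frequencies are roots has the orthogonal basis
\[
v_h\coloneqq\sum_i\sin(s_{i+h}-s_i)\,,\qquad h=1,\dots,N\,.
\]
Our zero mode will be $v\coloneqq v_1$.

\subsection{Dependence on the moments}
By \eqref{F0}, the terms of degree at most $q$ in $\F_0$ involve only $M_2,\dots,M_{q+1}$. Hence \eqref{formal} defines $\kappa_2,\dots,\kappa_{d-1}$ for any $\Gamma$-invariant forms $M_2,\dots,M_d$, whether or not they come from a configuration. All we need is that $M_2$ is positive definite and that
\begin{equation}\label{kernel}
\text{the frequencies with }M_2(\alpha)=2\text{ are exactly the roots of height }1\,.
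\end{equation}

\begin{lemma}[Structure of the coefficients]\label{lem1}
Assume \eqref{kernel} and let $2\leq q\leq d-1$.
\begin{enumerate}
\item[(a)] The coefficient $\kappa_q$ depends continuously on $M_2,\dots,M_{q+1}$. It is rational if these forms are rational.
\item[(b)] Adding an invariant form $H$ to $M_{q+1}$ changes $\kappa_q$ by $\frac{(-1)^q}{2q}\langle H(\nabla v)\rangle/\langle v^2\rangle$.
\item[(c)] If $q$ is even and $q<d-1$, then $\kappa_q=0$.
\item[(d)] If $q$ is odd or $q=d-1$, there is a rational invariant form $H$ of degree $q+1$ with $\langle H(\nabla v)\rangle\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The recursion \eqref{formal} consists of finitely many sums, products, and derivatives of trigonometric polynomials, and of divisions by non-zero eigenvalues of $L$. This gives (a). The only term of degree at most $q$ in $\F_0(f)$ that contains $M_{q+1}$ is
\[
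\frac{(-1)^{q+1}}{2q(q+1)}\Div\big((\nabla M_{q+1})(\nabla f)\big)\,.
\]
We insert $f=v$, multiply by $v$, and integrate by parts. Euler's identity gives (b).

Let $\alpha_i\coloneqq e_{i+1}-e_i$. The only linear relation among these vectors is $\sum_i\alpha_i=0$. So if a sum of an odd number of vectors $\pm\alpha_i$ vanishes, it has at least $d$ terms. If it has exactly $d$ terms, it is $\pm\sum_i\alpha_i$. By induction, all frequencies at order $x^q$ in \eqref{formal} are sums of $q$ vectors $\pm\alpha_i$. Thus $\kappa_q\neq0$ requires a vanishing sum of $q+1$ such vectors, which proves (c).

For odd $q$ take $H=|\xi|^{q+1}$ in (d). For $q=d-1$ choose a rational linear form $\phi$ with all $\phi(\alpha_i)\neq0$. Then $\phi(\nabla v)=\sum_i\phi(\alpha_i)\cos(\alpha_i\cdot s)$, and so $\langle\phi(\nabla v)^d\rangle=2^{1-d}\,d!\prod_i\phi(\alpha_i)\neq0$. We let $H$ be the $\Gamma$-average of $\phi^d$.
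\end{proof}

\subsection{A nearly resonant limit}
For $\epsilon>0$ and $\eta=(\eta_2,\dots,\eta_N)$ we consider the forms
\begin{equation}\label{moments}
M_2(\xi)=|\xi|^2+2\epsilon^2\sum_{h=2}^N\eta_h\sum_i\xi_i\xi_{i+h}\,,\qquad M_q=\epsilon^{q-2}Y_q\quad(3\leq q\leq d)\,,
\end{equation}
where $Y_4,\dots,Y_d$ are fixed invariant forms and
\begin{equation}\label{Y3}
Y_3(\xi)\coloneqq\frac32\sum_{h=1}^N\sum_i\xi_i\xi_{i+h}(\xi_i-\xi_{i+h})\,.
\end{equation}
With $\eta_1\coloneqq0$ we have $Lv_h=\epsilon^2\eta_hv_h$. We keep $\eta$ close to $\eta^*$, where
\[
\eta^*_h\coloneqq\frac{h-1}4\,.
\]
Then \eqref{kernel} holds for all small $\epsilon>0$.

The limit $\epsilon\to0$ is governed by the polynomial
\[
V(y)\coloneqq\frac12\sum_h\eta_hy_h^2-\frac14\sum_{a+b=c}y_ay_by_c+\frac14\sum_{a+b+c=d}y_ay_by_c+\frac18|y|^4\,,\qquad y\in\R^N\,,
\]
in which all indices run through $1,\dots,N$. By the implicit function theorem, the equations $y_1=x$ and $\partial_2V=\dots=\partial_NV=0$ have a unique small solution $y(x,\eta)$. We set
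\[
W(x,\eta)\coloneqq V(y(x,\eta))\,.
\]

\begin{lemma}[Reduction to a finite system]\label{lem2}
For $2\leq q\leq d-1$ the function $\hat\kappa_q(\epsilon,\eta)\coloneqq\epsilon^{q-3}\kappa_q$ extends smoothly to a neighborhood of $(0,\eta^*)$. Moreover, $\hat\kappa_q(0,\eta)$ is the coefficient of $x^q$ in $\partial_xW(x,\eta)$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Write $f=\epsilon g+\epsilon^3R$ with $g=\sum_hy_hv_h\in K$ and $R\perp K$. Inserting this and \eqref{moments} into \eqref{F0}, we find
\begin{equation}\label{rescaled}
\epsilon^{-3}\F_0(f)=\sum_h\eta_hy_hv_h+LR+\mathcal Q_0(g,g)+\mathcal C_0(g)+\epsilon^2\mathcal E\,.
\end{equation}
Here $\mathcal Q_0$ is defined as in \eqref{LQC} with $Y_3$ in place of $M_3$, and $\mathcal C_0(g)\coloneqq-\frac1{24}\tr((\nabla^2g)^3)$. The term $\mathcal E$ is a formal series of degree at least two in $(g,R)$ whose coefficients are polynomials in $(\epsilon,\eta)$.

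The linear part of \eqref{rescaled} is invertible on the complement of $v$, also at $\epsilon=0$. So we can carry out the recursion \eqref{formal} for the right side of \eqref{rescaled}, with $y_1=x$. The resulting coefficients are smooth in $(\epsilon,\eta)$. By uniqueness they equal $\epsilon^{q-3}\kappa_q$ for $\epsilon>0$. At $\epsilon=0$ the projection of \eqref{rescaled} onto $K$ does not involve $R$. Since $\partial_xW=\partial_1V$, it remains to show that the coefficient of $v_h$ in this projection is $\partial_hV(y)$.

\emph{Step 2.} Write $g=\sum_\alpha c_\alpha e^{i\alpha\cdot s}$. For a root of height $a$ we have $c_\alpha=\pm y_a/(2i)$, with the plus sign if $\alpha$ is positive. Fix the positive root $\delta=e_h-e_0$. The Fourier coefficient of $\mathcal Q_0(g,g)$ at $\delta$ is
\[
\frac i4\sum_{\alpha+\beta=\delta}Y_3(\alpha,\beta,\delta)\,c_\alpha c_\beta\,.
\]
The form $Y_3$ equals $3$ on all positive roots, and $3Y_3(\alpha,\beta,\delta)=Y_3(\delta)-Y_3(\alpha)-Y_3(\beta)$. Hence $Y_3(\alpha,\beta,\delta)$ equals $-1$, $1$, or $3$ according as two, one, or none of $\alpha,\beta$ are positive.

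The decompositions of $\delta$ are $\{\alpha,\beta\}=\{e_l-e_0,e_h-e_l\}$ with $l\neq0,h$, and each occurs twice in the sum. In the three cases the heights $a,b$ of $e_l-e_0$ and $e_h-e_l$ satisfy $a+b=h$, $|a-b|=h$, and $a+b+h=d$, respectively. Each such ordered pair $(a,b)$ arises from exactly one $l$. Multiplying by $2i$, we see that the coefficient of $v_h$ in $\mathcal Q_0(g,g)$ is
\begin{equation}\label{quad}
-\frac14\sum_{a+b=h}y_ay_b-\frac12\sum_{a=1}^{N-h}y_ay_{a+h}+\frac34\sum_{a+b+h=d}y_ay_b\,.
\end{equation}

\emph{Step 3.} The Fourier coefficient of $\mathcal C_0(g)$ at $\delta$ is
\[
\frac1{24}\sum_{\alpha+\beta+\gamma=\delta}(\alpha\cdot\beta)(\beta\cdot\gamma)(\gamma\cdot\alpha)\,c_\alpha c_\beta c_\gamma\,.
\]
The three inner products lie in $\{0,\pm1,\pm2\}$ and add up to $-2$, because $|\delta|^2=2$. If none of them vanishes, one of them must equal $-2$. So only permutations of $(\delta,\beta,-\beta)$ contribute, each with the product $2(\beta\cdot\delta)^2$. The pair $\{\pm\delta\}$ gives three terms with product $8$. Every other pair $\{\pm\beta\}$ that is not orthogonal to $\delta$ gives six terms with product $2$. The coefficient is therefore
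\[
\frac12c_\delta\Big(\sum_{l\neq0}|c_{e_l-e_0}|^2+\sum_{l\neq h}|c_{e_l-e_h}|^2\Big)=\frac12|y|^2c_\delta\,.
\]
Thus the projection of $\mathcal C_0(g)$ onto $K$ is $\frac12|y|^2g$. Finally, $\partial_hV$ is the sum of $\eta_hy_h$, the expression \eqref{quad}, and $\frac12|y|^2y_h$, as required.
\end{proof}

The reason for the choices \eqref{Y3} and $\eta^*$ is that a geometric sequence is almost a critical point of $V$. A similar cancellation lies behind the periodic waves of the Benjamin--Ono equation \cite{Be}.

\begin{lemma}[Cancellation and transversality]\label{lem3}
We have $\hat\kappa_q(0,\eta^*)=0$ for $2\leq q\leq2N-1$. If $N\geq2$, the matrix $\big(\partial_{\eta_h}\hat\kappa_{2j-1}(0,\eta^*)\big)_{j,h=2}^N$ is invertible.
\end{lemma}

\begin{proof}
Let $\eta=\eta^*$ and $y^*(x)\coloneqq(x,x^2,\dots,x^N)$. By \eqref{quad},
\[
\partial_hV(y^*)=\Big(\eta_h^*-\frac{h-1}4\Big)x^h-\frac{x^h}2\sum_{a=1}^{N-h}x^{2a}+\frac{x^h}2\sum_{a=1}^Nx^{2a}+\mathcal O(x^{d-h})=\mathcal O(x^{d-h})\,.
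\]
Consequently, $\frac d{dx}V(y^*)=\sum_hhx^{h-1}\partial_hV(y^*)=\mathcal O(x^{d-1})$ and $V(y^*)=\mathcal O(x^d)$. Since $d-h\geq N+1$ and $\eta^*_2,\dots,\eta^*_N\neq0$, we also get $y(x,\eta^*)=y^*(x)+\mathcal O(x^{N+1})$. As $y(x,\eta^*)$ is critical in the last $N-1$ variables,
\[
W(x,\eta^*)=V(y^*)+\mathcal O(x^{2N+2})=\mathcal O(x^d)\,.
\]
By Lemma \ref{lem2} this is the first assertion. Criticality also gives
\[
\partial_{\eta_h}W(x,\eta^*)=\tfrac12y_h(x,\eta^*)^2=\tfrac12x^{2h}+\mathcal O(x^{2h+1})\,.
\]
So the entry $(j,h)$ of the matrix vanishes for $j<h$ and equals $h$ for $j=h$.
\end{proof}

\subsection{Proof of Proposition \ref{prop3}}
The passage from forms to configurations rests on the following lemma, which we prove in Section \ref{sec5}.

\begin{lemma}[Realization of rational moments]\label{lem4}
Let $d\geq3$ and let $\Gamma\subset GL_D(\Z)$ be a finite group. Let $Y_2,Y_3$ be rational invariant forms of degrees $2$ and $3$, with $Y_2$ positive definite. Then there are rational invariant forms $Y_4,\dots,Y_d$, a neighborhood $\mathcal U$ of $(Y_2,\dots,Y_d)$, and $P_0\in\N$ with the following property. For every even $P\geq P_0$ and every rational invariant $(Y_2',\dots,Y_d')\in\mathcal U$ there is a configuration with group $\Gamma$ and moments
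\[
M_q=P^{2-q}Y_q'\,,\qquad2\leq q\leq d\,.
\]
\end{lemma}

We apply this with $Y_2=|\xi|^2$ and with $Y_3$ from \eqref{Y3}, and we use the resulting $Y_4,\dots,Y_d$ in \eqref{moments}. We take $\mathcal U$ open.

\emph{Step 1.} Let $\sigma\coloneqq0$ if $n$ is odd. If $n$ is even, let $\sigma$ be a small non-zero number of the desired sign. By Lemmas \ref{lem2} and \ref{lem3} and the implicit function theorem, for all small $\epsilon>0$ there is an $\eta$ close to $\eta^*$ with
\[
(\hat\kappa_3,\hat\kappa_5,\dots,\hat\kappa_{2N-1})(\epsilon,\eta)=(0,\dots,0,\sigma)\,.
\]
For $N=1$ this condition is empty. We now fix $\epsilon=1/P$, where $P\geq P_0$ is even and so large that \eqref{kernel} holds and $(M_2,Y_3,\dots,Y_d)\in\mathcal U$. In view of Lemma \ref{lem1}(c), we have $\kappa_q=0$ for $2\leq q\leq n$. If $n$ is even, $\kappa_{n+1}$ has the desired sign.

\emph{Step 2.} Replace $\eta$ by a nearby rational vector $\eta'$. This preserves \eqref{kernel}. The coefficients $\kappa_q$ with even $q\leq n$ still vanish, and those with odd $q\leq n$ become small rational numbers. For $q=3,5,\dots$ up to $n$, in this order, we add to $M_{q+1}$ a rational multiple of the form $H$ from Lemma \ref{lem1}(d) so that $\kappa_q$ becomes zero. This is possible by Lemma \ref{lem1}(a) and (b), and it does not alter the earlier coefficients.

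Since $\epsilon$ is fixed, all these changes tend to zero as $\eta'\to\eta$. For even $n$ we may thus assume that $\kappa_{n+1}$ keeps its sign. For odd $n$ we have $n+1=d-1$, and an arbitrarily small rational change of $M_d$ achieves $\kappa_{n+1}\neq0$.

\emph{Step 3.} We have found rational invariant forms $M_2,\dots,M_d$ that satisfy \eqref{kernel}, for which $\kappa_{n+1}$ is the first non-zero coefficient, and for which $(P^{q-2}M_q)_{q=2}^d\in\mathcal U$. By Lemma \ref{lem4} they are the moments of a configuration. This configuration has order $n$. \qed

\section{Solving a Diophantine moment problem}\label{sec5}

Lemma \ref{lem4} asks for a simultaneous representation of several rational numbers by sums of fractions. It is reminiscent of Graham's work on sums of unit fractions \cite{Gr}. We remove the denominators one at a time and finish with a standard fact on finitely generated semigroups.

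\subsection{Proof of Lemma \ref{lem4}}
Let $\mathcal P$ be the space of tuples $Z=(Z_1,\dots,Z_d)$, where $Z_q$ is a form of degree $q$ on $\R^D$. We equip it with the sum of the absolute values of all coefficients as a norm. For $b\in2\Z^D$ and $p\in\N$ put
\[
\pi(b)\coloneqq\big((b\cdot\xi)^q\big)_{q=1}^d\,,\qquad\rho_pZ\coloneqq(p^{1-q}Z_q)_{q=1}^d\,.
\]
Then $\rho_p\rho_{p'}=\rho_{pp'}$. On the subspace $\mathcal P'\coloneqq\{Z_1=0\}$ the operator $\rho_p$ has norm at most $1/p$.

\emph{Step 1.} Let $\mathcal K$ be the convex cone generated by all $\pi(b)$. The linear functionals on $\mathcal P$ correspond, by evaluation at $\pi(b)$, to the polynomials in $b$ of degree at most $d$ without constant term. A non-zero polynomial does not vanish on $2\Z^D$, so $\mathcal K$ has non-empty interior.

We claim that $(0,Y_2,Y_3)$ is an interior point of the projection of $\mathcal K$ onto the first three components. Otherwise there is a non-zero polynomial $\phi=\phi_1+\phi_2+\phi_3$, with $\phi_q$ homogeneous of degree $q$, that is non-negative on $2\Z^D$ and whose pairing with $(0,Y_2,Y_3)$ is non-positive. Considering large positive and negative multiples of $b$, we see that $\phi_3=0$ and that $\phi_2$ is positive semi-definite. The pairing is then the trace of the product of the matrices of $\phi_2$ and $Y_2$. As $Y_2$ is positive definite, this forces $\phi_2=0$. Then also $\phi_1=0$, a contradiction.

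The interior of a convex set with non-empty interior projects onto the interior of its image. Hence $\mathcal K$ has an interior point $Y=(0,Y_2,Y_3,Y_4,\dots,Y_d)$. We may take it rational and, by averaging, $\Gamma$-invariant. By surrounding $Y$ with a simplex in $\mathcal K$, we find a finite set $S=-S\subset2\Z^D$ such that $Y$ is interior to the cone $\mathcal K_S$ generated by $\pi(S)$.

\emph{Step 2.} Let $\mathcal S$ be the semigroup and $\Lambda$ the group generated by $\pi(S)$, where $0\in\mathcal S$. Then $\Lambda$ is a lattice of full rank. Put $E\coloneqq\sum_{b\in S}\pi(b)$, which lies in $\mathcal P'$ because $S=-S$. Every element of $\Lambda$ lies in $\mathcal S$ after adding a large multiple of $E$. This has two consequences.

First, $\mathcal S'\coloneqq\mathcal S\cap\mathcal P'$ generates the group $\Lambda'\coloneqq\Lambda\cap\mathcal P'$. Second, there is a $B_0\in\N$ such that
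\begin{equation}\label{deep}
Z\in\Lambda\ \text{ and }\ Z-B_0E\in\mathcal K_S\qquad\text{imply}\qquad Z\in\mathcal S\,.
\end{equation}
To see this, write $Z-B_0E$ as a non-negative combination of $\pi(S)$ and round the coefficients down. The remainder belongs to a fixed finite subset of $\Lambda$. We choose $B_0$ so that each element of this subset lies in $\mathcal S-B_0E$.

\emph{Step 3.} Choose $c\in\N$ such that $\Lambda'$ contains the lattice $\Lambda_0$ of all $Z\in\mathcal P'$ with coefficients in $c\Z$. For $\ell\in\N$ we have $\Lambda_0\subset\rho_\ell\Lambda_0\subset\rho_\ell\Lambda'$. The image of $\rho_\ell\mathcal S'$ generates the finite group $\rho_\ell\Lambda'/\Lambda_0$. Being a semigroup, it is the whole group. So there is a constant $C_\ell$ such that every element of $\rho_\ell\Lambda_0$ is congruent modulo $\Lambda_0$ to an element of $\rho_\ell\mathcal S'$ of norm at most $C_\ell$. Applying $\rho_p$, we obtain
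\begin{equation}\label{descent}
\rho_{p\ell}\Lambda_0\subset\rho_p\Lambda_0+\{Z\in\rho_{p\ell}\mathcal S':\ |Z|\leq C_\ell/p\}\qquad\text{for all }p,\ell\in\N\,.
\end{equation}

Now let $Z\in\mathcal P'$ be rational. Then $Z\in\rho_\ell\Lambda_0$ for some $\ell$. Choose $j$ with $2^j\geq C_\ell$, and note that $Z\in\rho_{2^j\ell}\Lambda_0$. We use \eqref{descent} once with $(p,\ell)=(2^j,\ell)$ and then with the pairs $(2^{j-1},2),\dots,(1,2)$. The outcome is
\begin{equation}\label{split}
Z=Z^0+Z^1\,,\qquad Z^0\in\Lambda_0\,,\qquad|Z^1|\leq1+2C_2\,,
\end{equation}
where $Z^1$ is a finite sum of terms $\rho_p\pi(b)$. The point is that the bound on $Z^1$ does not depend on the denominators of $Z$.

\emph{Step 4.} Let $\mathcal U$ be a small ball around $Y$ in $\mathcal P'$ whose closure lies in the interior of $\mathcal K_S$. Let $Y'\in\mathcal U$ be rational and invariant, and apply \eqref{split} to $Z=PY'/|\Gamma|$. Then
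\[
\frac{|\Gamma|}P(Z^0-B_0E)=Y'+\mathcal O(1/P)
\]
uniformly in $Y'$. For $P\geq P_0$ this point lies in $\mathcal K_S$, and \eqref{deep} gives $Z^0\in\mathcal S$. Therefore $Z$ is a finite sum of terms $\rho_p\pi(b)$.

We apply $\rho_P$ and add up the images of this representation under all elements of $\Gamma$. This yields a $\Gamma$-invariant finite family of pairs $(p_j,b_j)$ with $p_j\in P\N$, $b_j\in2\Z^D$, and
\[
\sum_jb_j=0\,,\qquad\sum_jp_j^{1-q}(b_j\cdot\xi)^q=P^{2-q}Y_q'(\xi)\quad(2\leq q\leq d)\,.
\]
All $p_j$ are even because $P$ is. Finally, we add the pair $(1,0)$. Then $a_j=b_j$ for all $j$, and these vectors span $\R^D$ since $Y_2'$ is positive definite. This is the required configuration. \qed

\end{document}
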